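\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fF}{\mathfrak{F}}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{problem}[thm]{Problem}

\begin{document}

\title{Stable Cohomotopy Seiberg--Witten Theory and the Topology of Symplectic Calabi--Yau Four-Manifolds with Positive First Betti Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed symplectic 4-manifold $X$ with vanishing first Chern class satisfies $\dim H^1(X;\F_2)\le 4$. With rational coefficients this is a theorem of Bauer and Li, which leaves the fundamental group largely undetermined. The bound modulo 2 implies that the profinite completion of $\pi_1(X)$ is virtually prosolvable, and that every linear representation of $\pi_1(X)$ has virtually solvable image. The main application is the topological form of the classification conjecture for symplectic Calabi--Yau 4-manifolds in the case of linear fundamental groups. A closed symplectic 4-manifold with torsion first Chern class and linear fundamental group is homeomorphic to a K3 surface, an Enriques surface, or a torus bundle over a torus.
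\end{abstract}

\tableofcontents

\section{Introduction and the main results}

\subsection{The theorem of Bauer and Li}

Furuta \cite{Fu} showed how to replace the monopole equations on a closed 4-manifold by a map of finite dimensional spaces. Bauer and Furuta \cite{BF} turned this map into a stable cohomotopy refinement of the Seiberg--Witten invariant. For a spin structure the map commutes with the group $Pin(2)$. This symmetry has strong consequences for symplectic 4-manifolds with $c_1=0$, which are called symplectic Calabi--Yau 4-manifolds.

Throughout, manifolds are connected and oriented unless they arise as fibres, zero sets or cycles in a cobordism group. We write $\chi$ for the Euler characteristic and $\tau$ for the signature.

\begin{thm}[Bauer \cite{Bau}, Li \cite{Li1,Li2}]\label{BL}
Let $X$ be a closed symplectic 4-manifold with $c_1(X)=0$. Then $(b^+,b_1,\tau)$ is one of
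\[
(3,0,-16),\qquad (3,4,0),\qquad (2,3,0),\qquad (1,2,0).
\]
In particular, $\chi(X)=0$ if $b_1(X)>0$.
\end{thm}

The case $b_1=0$ goes back to Morgan and Szab\'o \cite{MSz}. The manifolds in Theorem \ref{BL} with $b^+>1$ are a basic supply of summands in the non-vanishing theorem of Ishida and Sasahira \cite{IS} for connected sums with positive first Betti number. Those authors note that the first three cases are realized by a K3 surface, the 4-torus and a primary Kodaira surface, and they ask for further summands. For symplectic summands with $c_1=0$, their question is part of a well-known classification problem. By a \emph{torus bundle} we mean an orientable $T^2$-bundle over $T^2$.

\begin{conj}[cf.\ \cite{Don,Li1}]\label{conj}
A closed symplectic 4-manifold whose first Chern class is torsion is diffeomorphic to a K3 surface, an Enriques surface or a torus bundle.
\end{conj}

Theorem \ref{BL} confirms this at the level of rational homology groups. Friedl and Vidussi \cite{FV} showed that, for a large class of fundamental groups, the group determines the manifold up to homotopy equivalence, and sometimes up to homeomorphism. Manifolds with a given fibration have been treated as well; see for instance \cite{LN}.

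The difficulty that remains is to find out which groups occur. Theorem \ref{BL} bounds the rational Betti numbers of all finite coverings, but this is weak information about a group. For example, every subgroup of finite index in the linear group $\Z^4\times SL_3(\Z)$ has first Betti number 4.

\subsection{The main results}

Our first result controls the 2-torsion in homology. Let $\Z_{(2)}$ be the ring of integers localized at 2. An \emph{Albanese map} of $X$ is a smooth map $\alpha:X\to T^{b_1(X)}$ which induces an isomorphism on $H^1(\,\cdot\,;\Z)$.

\begin{main}\label{A}
Let $X$ be a closed symplectic 4-manifold with $c_1(X)=0$. Then
\[
\dim H^1(X;\F_2)\le 4 ,
\]
and $X$ has the same homology groups with coefficients in $\Z_{(2)}$ as a K3 surface or a torus bundle. If $b_1(X)=4$, the Albanese map induces an isomorphism on homology with coefficients in $\Z_{(2)}$.
\end{main}

The bound is attained for each of the values $b_1=2,3,4$. It applies to every finite covering, and in this form it is a severe restriction on the fundamental group.

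\begin{main}\label{B}
Let $X$ be a closed symplectic 4-manifold whose first Chern class is torsion. Then the profinite completion of $\pi_1(X)$ has an open prosolvable subgroup. Every finite dimensional representation of $\pi_1(X)$, over any field, has virtually solvable image.
\end{main}

The next theorem is the main result of this article.

\begin{main}\label{C}
Let $X$ be a closed symplectic 4-manifold whose first Chern class is torsion. Assume that $\pi_1(X)$ satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] it is linear over some field;
\item[(b)] some subgroup of finite index is residually a finite 2-group;
\item[(c)] it is residually finite and amenable.
\end{enumerate}
Then $X$ is homeomorphic to a K3 surface, an Enriques surface or a torus bundle.
\end{main}

The manifolds in Conjecture \ref{conj} all have linear fundamental group. So, up to homeomorphism, the conjecture is equivalent to the linearity of $\pi_1(X)$. For the summands considered in \cite{IS} we obtain the following.

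\begin{cor}\label{corIS}
A closed symplectic 4-manifold with $c_1=0$, $b^+>1$ and linear fundamental group is homeomorphic to a K3 surface, the 4-torus or a primary Kodaira surface.
\end{cor}

For one class of manifolds a different argument handles all primes, and residual finiteness alone is enough.

\begin{main}\label{D}
Let $X$ be a closed symplectic 4-manifold with $c_1(X)=0$. Assume that every finite covering of $X$ has $b_1=2$, and that the cup product on $H^1(X;\Q)$ is non-zero. Then every subgroup of every finite quotient of $\pi_1(X)$ is generated by four elements. If $\pi_1(X)$ is residually finite, then $X$ is homeomorphic to a torus bundle.
\end{main}

We do not prove Conjecture \ref{conj} in full. Nothing is claimed about diffeomorphism types, and the hypothesis on the group in Theorem \ref{C} is not removed. Section \ref{final} describes what is missing.

The proof of Theorem \ref{A} compares the Seiberg--Witten invariants of all spin structures at once. Modulo 2, the invariant of a spin structure is the spin cobordism class of a fibre of the Albanese map. As a function on the affine space of spin structures, it is therefore a polynomial of degree at most $4-b_1$. On the other hand, by Taubes's theorems this function is the characteristic function of a subspace whose codimension is $\dim H^1(X;\F_2)-b_1$.

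Let us indicate what is taken from earlier work. The mod 2 invariants of spin structures were computed for homology tori by Ruberman and Strle \cite{RS}, and in general by Baraglia \cite{Bar}. Theorem \ref{formula} below is a spin cobordism form of the cases of that computation which we need, and we include a short proof in the same spirit. The plan of applying a Betti number bound to all finite coverings, and then using the work of Hillman and of Freedman and Quinn, is due to Friedl and Vidussi \cite{FV}. As far as we recall, the relevance of a bound with finite coefficients, through the Lubotzky alternative \cite{LS}, is also pointed out in their work. The group theoretic argument for Theorem \ref{B} is that of Lubotzky and Mann \cite{LM}. The use of disjoint lifts of a positive curve in Theorem \ref{D} follows Nori \cite{No}. To our knowledge, Theorems \ref{A}--\ref{D} are new.

Section \ref{s2} expresses the mod 2 invariant as a characteristic number of the Dirac index. Section \ref{s3} identifies this number and proves Theorem \ref{A}. Theorems \ref{B}, \ref{C} and \ref{D} are proved in Section \ref{s4}.

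\section{Finite dimensional approximation and a characteristic number}\label{s2}

In this section $X$ is a closed smooth 4-manifold with a spin structure $\ft$, and
\begin{equation}\label{hyp}
\chi(X)=\tau(X)=0,\qquad b:=b_1(X)\in\{2,3,4\}.
\end{equation}
Thus $b^+(X)=b-1$. Let $\fs_\ft$ be the spin$^c$ structure induced by $\ft$. Its Dirac operator has index zero, and its moduli space has expected dimension zero. When $b^+=1$ there are two chambers. Conjugation exchanges them, so the parity of $SW_X(\fs_\ft)$ is the same in both. Cohomology in this section has coefficients in $\F_2$.

\subsection{The Seiberg--Witten map of a spin structure}

Let $G=Pin(2)=S^1\cup jS^1\subset\mathbb H$. It acts on the Picard torus
\[
P=H^1(X;\R)/H^1(X;\Z)\cong(\R/\Z)^b ,
\]
with $S^1$ acting trivially and $j$ acting by $-1$. A \emph{quaternionic bundle} over $P$ is a complex vector bundle with a lift of this action, such that $S^1$ acts by scalars and $j$ acts antilinearly. Let $KQ(P)$ be the Grothendieck group of such bundles. The Dirac operators of $\ft$, coupled to the flat line bundles parametrized by $P$, have an index $\Ind D\in KQ(P)$.

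We use the finite dimensional approximation of the Seiberg--Witten map in the following standard form. See \cite{BF}, and \cite{Bau,Li2} for the action of $G$ over $P$.

\begin{prop}\label{fda}
There are quaternionic bundles $V,V'$ over $P$ of the same real rank $4n>0$ with $[V]-[V']=\Ind D$, real vector spaces $U$ and $H$ with $\dim H=b^+(X)$, and a smooth $G$-equivariant map over $P$
\[
f=(f',g,h):V\times U\longrightarrow V'\times U\times H .
\]
Here $S^1$ acts trivially and $j$ acts by $-1$ on $U$ and $H$. For suitable $R,\varepsilon>0$, and with $B=\{(z,y)\in V\times U: |z|^2+|y|^2\le R^2\}$, the following hold.
\begin{enumerate}
\item[(i)] $f(0,y)=(0,y,0)$ for all $y\in U$.
\item[(ii)] $|f|>\varepsilon$ on $\partial B$.
\item[(iii)] Let $\eta\in H$ with $|\eta|=\varepsilon$. After a small $S^1$-equivariant perturbation which makes $f$ transverse to $(0,0,\eta)$, the number of $S^1$-orbits in $B\cap f^{-1}(0,0,\eta)$ is congruent to $SW_X(\fs_\ft)$ modulo 2.
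\end{enumerate}
\end{prop}

In (iii), $\eta$ is a harmonic self-dual perturbation of the equations, for which there are no reducible solutions. For the comparison with the usual count when $b_1>0$ and $b^+\ge1$, see also \cite{OT,Bar}.

\subsection{A characteristic number of quaternionic bundles}

Recall that $H^*(BG)=\F_2[u,v]/(u^3)$. Here $u$ has degree 1 and is pulled back from $B(G/S^1)$, while $v$ has degree 4 and is the Euler class of the $G$-module $\mathbb H$.

Let $x_i\in H^1_G(P)$ be the equivariant Poincar\'e dual of the subtorus on which the $i$-th coordinate vanishes. The normal line of this subtorus has Euler class $u$, so $x_i^2=ux_i$. The Leray--Hirsch theorem gives
\[
H^*_G(P)=A[v],\qquad A=\F_2[u,x_1,\dots,x_b]/(u^3,\ x_i^2+ux_i).
\]
The graded algebra $A$ vanishes above degree $b+2$. In degree $b+2$ it is spanned by $\theta=u^2x_1\cdots x_b$.

Let $V$ be a quaternionic bundle of real rank $4n$. Its fibre over $0\in P$ is $\mathbb H^n$. Its equivariant Euler class is therefore a monic polynomial
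\[
e(V)=v^n+p_1(V)v^{n-1}+\dots+p_n(V),\qquad p_i(V)\in A^{4i}.
\]

\begin{defn}
Define $\lambda(V)\in\F_2$ by $u^{b-2}p_1(V)=\lambda(V)\,\theta$.
\end{defn}

\begin{lem}\label{lambda}
\begin{enumerate}
\item $\lambda$ extends to a homomorphism $KQ(P)\to\F_2$.
\item $\lambda$ vanishes on every class pulled back by a projection $P\to(\R/\Z)^{b-1}$ which omits one coordinate.
\item If $V$ and $V'$ have the same real rank $4n>0$, and $S(V)$ is the sphere bundle of $V$, then
\[
\big\langle u^{b-2}e(V'),[S(V)/G]\big\rangle=\lambda([V]-[V']).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The Euler class is multiplicative, so $p_1$ is additive. This proves the first claim. For a bundle as in the second claim, $p_1$ does not involve the omitted variable $x_k$. Hence $u^{b-2}p_1$ is not $\theta$, and it must be zero.

For the third claim, note that $G$ acts freely on $S(V)$. The quotient is a closed connected manifold of dimension $b+4n-2$. Since $e(V)$ is monic, it is not a zero divisor, and the Gysin sequence gives
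\[
H^*(S(V)/G)=A[v]/(e(V)).
\]
This is a free $A$-module on $1,v,\dots,v^{n-1}$, so its top class is $\theta v^{n-1}$. In this ring
\[
u^{b-2}e(V')=u^{b-2}\big(e(V')-e(V)\big)=\sum_{i\ge1}u^{b-2}\big(p_i(V')-p_i(V)\big)v^{n-i}.
\]
The coefficient of $v^{n-i}$ lies in $A^{b-2+4i}$, which is zero for $i\ge2$. The remaining term is $\lambda([V]-[V'])\,\theta v^{n-1}$.
\end{proof}

\subsection{The mod 2 invariant}

\begin{prop}\label{count}
Under the assumption \eqref{hyp}, we have $SW_X(\fs_\ft)\equiv\lambda(\Ind D)\pmod 2$.
\end{prop}

\begin{proof}
Take $f$ as in Proposition \ref{fda}. By (i), there is a number $0<\delta<R/2$ such that
\begin{equation}\label{small}
|h(z,y)|<\varepsilon,\qquad |g(z,y)-y|<R/4\qquad\text{for $(z,y)\in B$ with $|z|\le\delta$.}
\end{equation}
The group $G$ acts freely where $z\ne0$. We may therefore perturb $f$ equivariantly near $B^*=B\cap\{|z|\ge\delta\}$, keeping (ii) and \eqref{small}, so that two conditions hold. First, $(f',g)$ is transverse to zero, both on $B^*$ and on the hypersurface $|z|=\delta$. Second, $\varepsilon$ is a regular value of $|h|$ on the zero set of $(f',g)$.

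Put
\[
W=\{(z,y)\in B^*:\ f'=0,\ g=0,\ |h|\le\varepsilon\}/G .
\]
By (ii), this set does not reach $\partial B$. It is a compact manifold of dimension $b-1$. Its boundary consists of a part $N$ on which $|h|=\varepsilon$ and a part $L$ on which $|z|=\delta$. These parts are disjoint by \eqref{small}. The class $u$ is defined on $W$, so
\[
\langle u^{b-2},[N]\rangle=\langle u^{b-2},[L]\rangle .
\]

Consider $N$ first. The component $h$ induces a map from $N$ to the projective space $\R P^{b-2}$ of $H$, and the generator of the cohomology of this projective space pulls back to $u$. Hence $\langle u^{b-2},[N]\rangle$ is the mod 2 degree of that map. The preimage of a regular value $\pm\eta$ is in bijection with the set of $S^1$-orbits in $B\cap f^{-1}(0,0,\eta)$. By (iii), the degree is $SW_X(\fs_\ft)$ modulo 2.

Now consider $L$. It is the zero set of $(f',g)$ in $(S(V)\times D)/G$, where $D\subset U$ is a disc of radius greater than $R/2$. By \eqref{small}, the linear homotopy from $g$ to the projection $(z,y)\mapsto y$ has no zeros over $\partial D$. The image of $[L]$ in the homology of $S(V)/G$ is therefore Poincar\'e dual to $e(V')$. Lemma \ref{lambda} now gives $\langle u^{b-2},[L]\rangle=\lambda(\Ind D)$.
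\end{proof}

\section{Proof of Theorem \ref{A}}\label{s3}

We need the following results of Taubes. Write $\fs_\omega$ for the canonical spin$^c$ structure of a symplectic form $\omega$. When $b^+=1$, invariants are computed in the chamber determined by $\omega$.

\begin{thm}[Taubes \cite{T1,T2}]\label{taubes}
Let $(X,\omega)$ be a closed symplectic 4-manifold. Then $SW_X(\fs_\omega)=\pm1$. If $e\in H^2(X;\Z)$ is non-zero and $SW_X(\fs_\omega+e)\ne0$, then $e\cdot[\omega]>0$.
\end{thm}

In particular, $SW_X(\fs_\omega+e)=0$ for every non-zero torsion class $e$.

\subsection{The spin cobordism class of the Albanese fibre}

Let $X$ be a spin manifold satisfying \eqref{hyp}, and let $F$ be a regular fibre of an Albanese map $\alpha:X\to T^b$. The normal bundle of $F$ is framed, so a spin structure $\ft$ on $X$ induces one on $F$. Recall that $\Omega_0^{spin}\cong\Z$ and $\Omega_1^{spin}\cong\Omega_2^{spin}\cong\Z/2$.

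\begin{defn}
Let $\fF(\ft)\in\F_2$ be the class of $F$ in $\Omega^{spin}_{4-b}\otimes\F_2\cong\F_2$.
\end{defn}

For $b=4$ this is the parity of the degree of $\alpha$. For $b=3$ it is the parity of the number of non-bounding circles in $F$. For $b=2$ it is the Arf invariant of the surface $F$.

\begin{thm}\label{formula}
Under the assumption \eqref{hyp}, we have $SW_X(\fs_\ft)\equiv\fF(\ft)\pmod 2$ for every spin structure $\ft$.
\end{thm}

\begin{proof}
By means of $\alpha$, regard $P$ as the torus of flat line bundles on $T^b$. Let $M$ be any closed spin 4-manifold with a map $\varphi:M\to T^b$. Coupling its Dirac operator to the pull-backs of these bundles gives an index $\Ind(M,\varphi)\in KQ(P)$. By the index theorem for real families \cite{AS}, this index depends only on the class of $(M,\varphi)$ in $\Omega_4^{spin}(T^b)$, and it is additive. Composing with $\lambda$, we obtain a homomorphism
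\[
\Lambda:\Omega_4^{spin}(T^b)\longrightarrow\F_2
\]
which depends only on $b$. By Proposition \ref{count}, $SW_X(\fs_\ft)\equiv\Lambda(X,\ft,\alpha)$.

The stable splitting of the torus gives
\[
\Omega_4^{spin}(T^b)=\bigoplus_{I\subset\{1,\dots,b\}}\Omega^{spin}_{4-|I|}.
\]
The summand indexed by $I$ is represented by projections $N\times T^I\to T^I$ to the coordinate subtorus $T^I\subset T^b$. The component of $(M,\varphi)$ in the summand with $|I|=b$ is the class of a regular fibre of $\varphi$.

Suppose that $k\notin I$ and that $\varphi$ maps into $T^I$. Then the family of Dirac operators does not depend on the $k$-th coordinate of $P$, and $\Lambda(M,\varphi)=0$ by Lemma \ref{lambda}. So $\Lambda$ factors through the summand with $|I|=b$. Consequently
\[
SW_X(\fs_\ft)\equiv c_b\,\fF(\ft)
\]
for a constant $c_b\in\F_2$ depending only on $b$.

To find $c_b$, take $X=S^1\times Y$, where $Y$ is an oriented $T^2$-bundle over the circle with $b_1(Y)=b-1$. This manifold is symplectic with $c_1=0$. Its canonical spin$^c$ structure thus comes from a spin structure, and it has odd invariant by Theorem \ref{taubes}. Hence $c_b=1$.
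\end{proof}

\subsection{Varying the spin structure}

A function $q$ from an $\F_2$-vector space to $\F_2$ has \emph{degree at most $k$} if its sum over every affine subspace of dimension greater than $k$ is zero. It is enough to check this in dimension $k+1$.

\begin{lem}\label{degree}
The function $q(x)=\fF(\ft+x)$ on $H^1(X;\F_2)$ has degree at most $4-b$.
\end{lem}

\begin{proof}
Replacing $\ft$ by $\ft+x$ changes the spin structure of $F$ by $x|_F$. If $b=4$, then $q$ is constant. If $b=3$, then $q(x)=q(0)+\langle x,[F]\rangle$.

Let $b=2$, and let $\kappa$ be the quadratic form on $H_1(F;\F_2)$ defined by $\ft$. The usual formula for the change of the Arf invariant reads $q(x)=q(0)+\kappa(\hat x)$, where $\hat x$ is the Poincar\'e dual of $x|_F$. Since $\kappa$ is quadratic, $q$ has degree at most 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose first that $b_1(X)=0$. Then $\tau(X)=-16$. Theorem \ref{BL} applies to every finite covering of $X$, and the signature is multiplicative, so $X$ has no non-trivial finite covering. Hence $H_1(X;\Z)=0$, and $X$ has the integral homology of a K3 surface.

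Suppose now that $b=b_1(X)>0$. Then \eqref{hyp} holds by Theorem \ref{BL}. Since $c_1(X)=0$, we have $\fs_\omega=\fs_\ft$ for some spin structure $\ft$. Let
\[
\beta:H^1(X;\F_2)\longrightarrow H^2(X;\Z)
\]
be the Bockstein homomorphism. Then $\fs_{\ft+x}=\fs_\omega+\beta(x)$, and $\beta(x)$ is torsion. Theorems \ref{taubes} and \ref{formula} give
\[
q(x)=\fF(\ft+x)=
\begin{cases}1&\text{if }\beta(x)=0,\\ 0&\text{if }\beta(x)\ne0.\end{cases}
\]
The kernel of $\beta$ is the image of $H^1(X;\Z)$, so it has dimension $b$. Let $C$ be a complementary subspace. The sum of $q$ over $C$ is $q(0)=1$. Lemma \ref{degree} therefore forces $\dim C\le4-b$, and
\[
\dim H^1(X;\F_2)=b+\dim C\le4 .
\]

It follows that $H_1(X;\Z_{(2)})$ has rank at least 2 and is generated by four elements. So it is isomorphic to $(\Z^2\oplus\Z/m\oplus\Z/n)\otimes\Z_{(2)}$ for some $m,n\ge0$, where $\Z/0=\Z$. Consider the torus bundle whose fundamental group is generated by commuting elements $x,y$ of the fibre and lifts $s,t$ of the generators of the base, with
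\[
sxs^{-1}=xy^m,\qquad [s,y]=[t,x]=[t,y]=1,\qquad [s,t]=x^n .
\]
Its first homology is $\Z^2\oplus\Z/m\oplus\Z/n$. By Poincar\'e duality, $H_1$ and $\chi$ determine all homology groups of a closed oriented 4-manifold. So $X$ has the $\Z_{(2)}$-homology groups of this bundle.

Finally, let $b=4$. Then $H_*(X;\Z_{(2)})$ is free, with ranks $1,4,6,4,1$. The equality $q(0)=1$ says that $\alpha$ has odd degree. Hence $\alpha_*$ maps $H_*(X;\Z_{(2)})$ onto $H_*(T^4;\Z_{(2)})$, and it is an isomorphism.
\end{proof}

\section{Applications of Theorem \ref{A}}\label{s4}

In this section $X$ is a closed symplectic 4-manifold with torsion first Chern class, and $\pi=\pi_1(X)$. A torsion class is the Chern class of a flat line bundle with finite holonomy. So there is a finite covering $X_0\to X$ with $c_1(X_0)=0$. Put $\pi_0=\pi_1(X_0)$.

For a group $\Gamma$, write $d_p(\Gamma)=\dim H^1(\Gamma;\F_p)$. Applying Theorem \ref{A} to the finite coverings of $X_0$, we get
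\begin{equation}\label{d2}
d_2(\Gamma)\le4\qquad\text{for every subgroup $\Gamma\subset\pi_0$ of finite index.}
\end{equation}

\subsection{Finite quotients and linear representations}

We use a theorem of Tate \cite{Tate}. Let $S$ be a Sylow $p$-subgroup of a finite group, with Frattini subgroup $\Phi(S)$. If a normal subgroup $N$ satisfies $N\cap S\subset\Phi(S)$, then $N$ has a normal $p$-complement.

\begin{proof}[Proof of Theorem \ref{B}]
Let $S$ be a Sylow pro-2 subgroup of the profinite completion $\hat\pi_0$. The group $H^1(S;\F_2)$ is the direct limit of the groups $H^1(O;\F_2)$ over the open subgroups $O\supset S$. By \eqref{d2} it has dimension at most 4. Hence $\Phi(S)$ is open in $S$, and there is an open normal subgroup $N\subset\hat\pi_0$ with $N\cap S\subset\Phi(S)$.

Let $M\subset N$ be an open normal subgroup of $\hat\pi_0$. In $\hat\pi_0/M$, the subgroup $N/M$ meets the Sylow subgroup $SM/M$ in $(N\cap S)M/M$. This lies in the Frattini subgroup of $SM/M$. By Tate's theorem, $N/M$ is an extension of a 2-group by a group of odd order. It is solvable by the Feit--Thompson theorem \cite{FT}. So $N$ is prosolvable, and it is open in $\hat\pi$.

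Let $\Gamma$ be the preimage of $N$ in $\pi_0$. It is finitely generated, it has finite index in $\pi$, and all its finite quotients are solvable. Let $\rho:\pi\to GL_n(k)$ be a representation. Then $\rho(\Gamma)\subset GL_n(\mathcal R)$ for a finitely generated subring $\mathcal R\subset k$. The maximal ideals $\mathfrak m$ of $\mathcal R$ have finite residue fields, and their intersection is zero.

The image of $\Gamma$ in each finite group $GL_n(\mathcal R/\mathfrak m)$ is solvable. By Zassenhaus's theorem \cite{We}, its derived length is at most a number $\ell$ depending only on $n$. The $\ell$-th derived subgroup of $\rho(\Gamma)$ is then trivial modulo every $\mathfrak m$, and so it is trivial.
\end{proof}

\subsection{Groups of finite upper rank}

A group has \emph{finite upper rank} if there is a number $r$ such that every subgroup of every finite quotient is generated by $r$ elements. This property is unaffected by passing to subgroups or overgroups of finite index. We need three results.

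\begin{itemize}
\item If all Sylow subgroups of a finite group are generated by $r$ elements, then the group is generated by $r+1$ elements (Guralnick \cite{Gu}, Lucchini \cite{Lu}).
\item A finitely generated, residually finite group of finite upper rank has a torsion-free solvable subgroup of finite index (Mann and Segal \cite{MS}; see also \cite{LM,LS}).
\item Let $\Gamma$ be a finitely generated group whose pro-$p$ completion has a minimal presentation with $d\ge2$ generators and fewer than $d^2/4$ relations. Then $\Gamma$ is a Golod--Shafarevich group, and such groups are not amenable (Ershov \cite{Er}).
\end{itemize}

\begin{prop}\label{GS}
Suppose that $\pi$ does not have finite upper rank. Then $d_p(\Gamma)\ge7$ for some odd prime $p$ and some subgroup $\Gamma\subset\pi_0$ of finite index. Moreover, $\pi$ is not amenable.
\end{prop}

\begin{proof}
Suppose that $d_p(\Gamma)\le6$ for all primes $p$ and all $\Gamma\subset\pi_0$ of finite index. A $p$-subgroup of a finite quotient of $\pi_0$ is a quotient of such a $\Gamma$, so it is generated by six elements. Every subgroup of every finite quotient of $\pi_0$ is then generated by seven elements, contrary to the hypothesis. Hence $d:=d_p(\Gamma)\ge7$ for some $p$ and $\Gamma$, and $p$ is odd by \eqref{d2}.

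Let $X'$ be the covering with fundamental group $\Gamma$. If $b_1(X')$ were zero, the proof of Theorem \ref{A} would give $H_1(X';\Z)=0$. So $b_1(X')>0$ and $\chi(X')=0$. Therefore $\dim H^2(X';\F_p)=2d-2$.

The number of relations in a minimal presentation of the pro-$p$ completion $\hat\Gamma_p$ is $\dim H^2(\hat\Gamma_p;\F_p)$. This cohomology group injects into $H^2(\Gamma;\F_p)$, and hence into $H^2(X';\F_p)$. Since $2d-2<d^2/4$ for $d\ge7$, the group $\Gamma$ is not amenable.
\end{proof}

\subsection{Homeomorphism types}

We use the following results from the topology of 4-manifolds.

\begin{thm}\label{top}
Let $M$ be a closed oriented 4-manifold.
\begin{enumerate}
\item \textup{(Hillman \cite{Hi1})} Suppose that $\chi(M)=0$, and that $\pi_1(M)$ is elementary amenable and virtually torsion-free. Then one of the following holds: $\pi_1(M)$ has two ends; $\pi_1(M)$ is virtually an extension of $\Z$ by a subgroup of $\Q$; or $M$ is aspherical and $\pi_1(M)$ is virtually poly-$\Z$ of Hirsch length 4.
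\item \textup{(\cite[Chapters 5 and 6]{Hi2}, \cite{HKT})} If $M$ is spin, $\chi(M)=0$ and $\pi_1(M)\cong\Z^2$, then $M$ is homeomorphic to $S^2\times T^2$.
\item \textup{(Freedman and Quinn \cite[Section 11.5]{FQ})} If $M$ is aspherical and $\pi_1(M)$ is virtually poly-$\Z$, then every closed 4-manifold homotopy equivalent to $M$ is homeomorphic to $M$.
\end{enumerate}
\end{thm}

The group $\Z^2$ satisfies all the Betti number bounds, so it must be excluded separately.

\begin{lem}\label{Z2}
No closed symplectic 4-manifold with $c_1=0$ has fundamental group $\Z^2$.
\end{lem}

\begin{proof}
Let $M$ be such a manifold. By Theorems \ref{BL} and \ref{top}, it is homeomorphic to $S^2\times T^2$. By Theorems \ref{taubes} and \ref{formula}, it has a spin structure $\ft$ with $\fF(\ft)=1$.

On the other hand, $\fF(\ft)$ is the top component of the class of $(M,\ft,\alpha)$ in $\Omega_4^{spin}(T^2)$. The forgetful map from smooth to topological spin cobordism respects the splitting of the torus. It is an isomorphism in dimension 2, because $Top/O$ is 2-connected. So $\fF(\ft)$ may be computed on $S^2\times T^2$, with some spin structure. There the projection is an Albanese map, with fibre $S^2$. This gives $\fF(\ft)=0$, a contradiction.
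\end{proof}

\begin{prop}\label{class}
If $\pi$ is residually finite and has finite upper rank, then $X$ is homeomorphic to a K3 surface, an Enriques surface or a torus bundle.
\end{prop}

\begin{proof}
\emph{The case $b_1(X_0)>0$.} Here $\chi(X)=\tau(X)=0$, so $b_1(X)=b^+(X)+1\ge2$. Every subgroup of finite index in $\pi$ also has $b_1\ge2$. By the theorem of Mann and Segal, $\pi$ is virtually solvable and virtually torsion-free. We apply the first part of Theorem \ref{top}.

The group $\pi$ does not have two ends, because $b_1(\pi)\ge2$. Suppose that a subgroup $\Gamma\subset\pi_0$ of finite index is an extension of $\Z$ by a subgroup $J\subset\Q$. A generator of $\Z$ acts on $J$ as multiplication by a rational number. Since $b_1(\Gamma)\ge2$, we have $J\ne0$ and this number is 1. Then $\Gamma$ is finitely generated, torsion-free and abelian of rank 2, which contradicts Lemma \ref{Z2}. Hence $X$ is aspherical, and $\pi$ is torsion-free and virtually poly-$\Z$ of Hirsch length 4.

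Choose a surjection $\pi\to\Z^2$. Its kernel is torsion-free and virtually poly-$\Z$ of Hirsch length 2, so it is the fundamental group of a torus or a Klein bottle. In an extension of Poincar\'e duality groups, the orientation character of the kernel is the restriction of that of the whole group. Since $X$ is orientable, the kernel is $\Z^2$. Every extension of $\Z^2$ by $\Z^2$ is the fundamental group of a $T^2$-bundle over $T^2$. This bundle is homotopy equivalent to $X$, and it is homeomorphic to $X$ by Theorem \ref{top}.

\emph{The case $b_1(X_0)=0$.} This case is essentially known, and we recall the argument. We have seen that $X_0$ has no non-trivial finite covering. Since $\pi$ is residually finite, $X_0$ is simply connected. By Freedman's theorem \cite{FQ}, $X_0$ is homeomorphic to a K3 surface. Now
\[
8=\chi(X_0)+\tau(X_0)=|\pi|\cdot2\,(1+b^+(X))\ge4|\pi| ,
\]
so $|\pi|\le2$.

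Suppose that $|\pi|=2$. Then $b^+(X)=1$ and $\tau(X)=-8$. The intersection form is even, because $c_1(X)$ is torsion. By Rochlin's theorem $X$ is not spin, whereas its universal covering is spin. So $X$ has the same fundamental group, intersection form, $w_2$-type and Kirby--Siebenmann invariant as an Enriques surface. For finite cyclic groups these data determine the homeomorphism type, by Hambleton and Kreck \cite{HK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We show that (b) implies (a), that (a) implies (c), and that (c) implies the conclusion.

Assume (b). Choose a subgroup $\Gamma\subset\pi_0$ of finite index which embeds in its pro-2 completion $\hat\Gamma_2$. By \eqref{d2}, every open subgroup of $\hat\Gamma_2$ is topologically generated by four elements. So $\hat\Gamma_2$ is a pro-2 group of finite rank, and such a group is linear over the field of 2-adic numbers \cite[Chapter 7]{DDMS}. Inducing the representation from $\Gamma$ to $\pi$, we obtain (a).

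Assume (a). Then $\pi$ is residually finite by Malcev's theorem \cite{We}, and it is virtually solvable by Theorem \ref{B}. So (c) holds.

Assume (c). By Proposition \ref{GS}, $\pi$ has finite upper rank, and Proposition \ref{class} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corIS}]
An Enriques surface has $b^+=1$. By Theorem \ref{C}, we may therefore assume that $X$ is homeomorphic to a torus bundle with $b_1=4$ or $b_1=3$. The group $\pi$ is torsion-free and polycyclic of Hirsch length 4.

If $b_1=4$, the surjection $\pi\to\Z^4$ has trivial kernel. If $b_1=3$, the kernel of $\pi\to\Z^3$ is infinite cyclic, and it is central because $X$ is orientable. Then $\pi$ is the fundamental group of an oriented circle bundle over $T^3$ with non-zero Euler class. These bundles are the smooth manifolds underlying the primary Kodaira surfaces. In both cases the third part of Theorem \ref{top} completes the proof.
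\end{proof}

\subsection{Pseudoholomorphic curves and odd primes}

For Theorem \ref{D} we need two facts about a closed symplectic 4-manifold with $b^+=1$ and $b_1=2$. Let $a_1,a_2$ be a basis of its first integral cohomology.

The first is the wall crossing formula \cite{LL1}. If a spin$^c$ structure $\fs$ has even non-negative expected dimension, then its invariants in the two chambers differ by $\pm\frac12\,c_1(\fs)\cdot(a_1\cup a_2)$.

The second is Taubes's theorem \cite{T3}, in the form valid for $b^+=1$ \cite{LL2}. Suppose that the manifold is minimal, that $e\ne0$ and that $SW(\fs_\omega+e)\ne0$. Then $e$ is Poincar\'e dual to a sum $\sum m_i[C_i]$ with $m_i\ge1$. Here the $C_i$ are disjoint, connected, embedded symplectic surfaces with $C_i^2\ge0$.

\begin{proof}[Proof of Theorem \ref{D}]
Let $X'$ be any finite covering of $X$. It has $c_1=0$, $b_1=2$ and $b^+=1$, and it is minimal because it is spin. Its intersection form is the hyperbolic plane. So there is a class $e\in H^2(X';\Z)$ with $e^2=2$ and $e\cdot[\omega]>0$.

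Pull-back identifies $H^1(X;\Q)$ with $H^1(X';\Q)$, and it is injective on $H^2(X;\Q)$. So the class $a_1\cup a_2$ of $X'$ is rationally non-zero. It has square zero, and the orthogonal complement of $e$ is negative definite. Hence $e\cdot(a_1\cup a_2)\ne0$.

The structure $\fs_\omega+e$ has first Chern class $2e$ and expected dimension $e^2=2$. Its invariants in the two chambers therefore differ. By conjugation, the invariant in the chamber opposite to that of $\omega$ is $\pm SW_{X'}(\fs_\omega-e)$, which vanishes by Theorem \ref{taubes}. Thus $SW_{X'}(\fs_\omega+e)\ne0$.

Write $e=\sum m_i[C_i]$ as above. The adjunction formula gives $C_i^2=2g(C_i)-2$, and we have $\sum m_i^2C_i^2=2$. So one of the surfaces, say $C$, has self-intersection 2 and genus 2.

Let $Q$ be a finite quotient of $\pi_1(X')$, and let $X''\to X'$ be the corresponding covering. The components of the preimage of $C$ are disjoint and have positive self-intersection. Since $b^+(X'')=1$, there is only one component. This means that $\pi_1(C)$ maps onto $Q$, so $Q$ is generated by four elements.

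Every subgroup of a finite quotient of $\pi_1(X)$ is such a group $Q$ for some $X'$. This proves the first assertion. The second follows from Proposition \ref{class}.
\end{proof}

\section{Concluding remarks}\label{final}

Propositions \ref{GS} and \ref{class} describe any residually finite counterexample to the topological form of Conjecture \ref{conj}. It must have a finite covering with $c_1=0$ and $\dim H^1(\,\cdot\,;\F_p)\ge7$ for some odd prime $p$. The residually finite case would therefore follow from the next statement, even with 6 in place of 4.

\begin{conj}
A closed symplectic 4-manifold with $c_1=0$ satisfies $\dim H^1(X;\F_p)\le4$ for every prime $p$.
\end{conj}

Theorem \ref{A} is the case $p=2$. Theorem \ref{D} gives the statement for all $p$ under its additional hypotheses. We do not see how to adapt the proof of Theorem \ref{A} to odd primes, since it rests on conjugation, which is a symmetry of order two on the moduli space.

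The proof of Theorem \ref{D} suggests another route. By Theorem \ref{BL}, all finite coverings have $b^+\le3$. So the fundamental group of a connected embedded surface of positive self-intersection maps to a subgroup of index at most 3 in every finite quotient of $\pi_1(X)$. An affirmative answer to the following problem would thus give finite upper rank, and with it the topological classification for all residually finite fundamental groups.

\begin{problem}
Let $X$ be a closed symplectic 4-manifold with $c_1=0$. Is there a number $g$ such that every finite covering of $X$ contains a connected embedded surface of positive self-intersection and genus at most $g$?
\end{problem}

The methods of this article see the fundamental group only through its finite quotients. Even for $b_1=0$, they do not exclude an infinite group with no non-trivial finite quotient.

\end{document}
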